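\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A universal law for the zeroes of random $p$-adic systems}
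\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit law, as $n\to\infty$, of the zero scheme of $n$ random $p$-adic forms in $n+1$ variables, for any degrees at least two and any independent coefficients that are not concentrated modulo $p$. The limit is a Poisson process of complete intersection rings, weighted as in Serre's mass formula. We also prove convergence of moments, and give applications to systems of large degree and to lines on random hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

Over a field that is not algebraically closed, a system of equations has no generic number of solutions, and one asks instead how this number is distributed. Integral geometry gives the mean, provided that the law of the coefficients is invariant under a large group. The aim of this paper is to find the whole distribution for $p$-adic systems in many variables, and to show that it does not depend on the invariance. We first recall what is known.

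\subsection{The classical picture and the $p$-adic mean}

In the invariant Gaussian model over $\mathbb R$, a system of $n$ equations of degree $d$ has on average $d^{n/2}$ real solutions \cite{EK,ShSm}, and the fluctuations are Gaussian as $d\to\infty$ \cite{AADL}. The $p$-adic theory began with Evans \cite{Ev}. Kulkarni and Lerario proved a $p$-adic integral geometry formula and deduced that $n$ forms of any degree in $n+1$ variables, with independent uniform coefficients in $\Zp$, have on average exactly one zero in $\PP^n(\Qp)$ \cite[\S5.1]{KL}. Other means were computed in \cite{AEL,BKL}.

Much more is known for one polynomial in one variable. For uniform coefficients, Bhargava, Cremona, Fisher and Gajovi\'c found the distribution of the number of roots \cite{BCFG}, and Caruso found the correlation functions \cite{Car}. For unit roots in large degree, Shmueli showed that the mean is universal \cite{Shm}, and Shen showed the same for the correlations \cite{Shen}. We know of no corresponding results for systems over $\Qp$. Over $\Fp$, the number of solutions of a system with uniform coefficients is asymptotically Poisson \cite{FB}, but this does not settle the $p$-adic question.

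\begin{example}[Is the number of zeroes Poisson?]
Take uniform coefficients, and condition on a point of $\PP^n(\Fp)$ being a zero modulo $p$. The Jacobian there is a uniform $n\times n$ matrix. If it is invertible modulo $p$, the point lifts to exactly one zero. But it is singular with probability tending to $1-\prod_{i\ge1}(1-p^{-i})>0$, and then there may be no lift, or very many. So the zeroes come in clusters, however large $n$ is. A cluster is described by the local ring of the zero scheme, and it is the law of this ring that we have to find.
\end{example}

\subsection{The $p$-adic limit law}

Fix a prime $p$ and $\eps>0$. A random $\xi\in\Zp$ is \emph{$\eps$-balanced} if $\Pr(\xi\equiv a \bmod p)\le1-\eps$ for every $a$. Uniform variables and fair $0/1$ variables are examples, and so are random signs if $p$ is odd. A \emph{balanced system} consists of forms
\[
f_i=\sum_{|\alpha|=d_i}\xi_{i,\alpha}\,x_0^{\alpha_0}\cdots x_n^{\alpha_n},\qquad d_i\ge2,\quad i=1,\dots,n,
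\]
with independent $\eps$-balanced coefficients. The degrees and the laws of the coefficients may depend on $n$ in any way.

Let $Z\subset\PP^n_{\Zp}$ be the zero scheme and $\bar Z$ its special fibre. A closed point $x\in Z$ has \emph{degree} $e$ if its residue field has $p^e$ elements. We write $R_x$ for the completed local ring of $Z$ at $x$. The zeroes in $\PP^n(\Qp)$ that reduce to $x$ correspond to the ring homomorphisms $R_x\to\Zp$.

Let $\CC$ be the set of isomorphism classes of reduced local complete intersection rings that are free of finite rank over $\Zp$. For $R\in\CC$ let $q_R$ be the size of the residue field, and put
\[
w(R)=\frac{|\disc(R/\Zp)|_p}{\#\Aut R},\qquad \lambda(R)=w(R)\prod_{i\ge2}(1-q_R^{-i}).
\]

\begin{theorem}[Mass formula]\label{thm:mass}
For $q=p^e$ we have
\[
\sum_{R\in\CC,\ q_R=q}w(R)=\frac1e\prod_{i\ge1}(1-q^{-i})^{-1}.
\]
\end{theorem}

Let $(\Pi_R)_{R\in\CC}$ be independent Poisson variables with means $\lambda(R)$. Our main result is the following.

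\begin{theorem}[Universal limit law]\label{thm:law}
For a balanced system, let $X_R$ be the number of closed points $x\in Z$ with $R_x\cong R$. Fix $e$ and let $n\to\infty$. With probability tending to $1$, all closed points of degree at most $e$ have $R_x\in\CC$. The family $(X_R)_{q_R\le p^e}$ converges in total variation to $(\Pi_R)_{q_R\le p^e}$.
\end{theorem}

Let $N$ be the number of zeroes in $\PP^n(\Qp)$ that are isolated in the generic fibre of $Z$. Let $N^\circ\le N$ count those whose reduction is isolated in $\bar Z$. By Theorem \ref{thm:law}, with probability tending to $1$ both count all the zeroes, and both converge in law to
\[
N_\infty=\sum_{R\in\CC}\#\Hom(R,\Zp)\,\Pi_R .
\]

\begin{theorem}[Moments]\label{thm:moments}
The variable $N_\infty$ has mean $1$ and finite moments of all orders. For balanced systems and every $m\ge1$, we have $\EE(N^\circ)^m\to\EE N_\infty^m$ as $n\to\infty$. Moreover $\EE N^m\to\EE N_\infty^m$ in each of the following cases:
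\begin{enumerate}
\item[(a)] the coefficients are uniform, and the degrees are arbitrary;
\item[(b)] all degrees equal a number $d$ with $4p\,d^{m+1}(1-\eps)^{(d+1)/2}\le1$.
\end{enumerate}
\end{theorem}

We add four comments.

First, Theorem \ref{thm:law} also describes the zeroes over any finite extension $K$ of $\Qp$: their number converges in law to $\sum_R\#\Hom(R,\mathcal O_K)\Pi_R$. In particular the probability that the system is soluble over $K$ tends to $1-\exp(-\sum\lambda(R))$, where the sum is over the rings $R$ with an $\mathcal O_K$-point.

Second, $w$ is the weight in Serre's mass formula \cite{Se}, extended from maximal orders to complete intersections. For $e=1$ the total mass equals the total Cohen--Lenstra mass $\sum 1/\#\Aut G$ of the finite abelian $p$-groups \cite{CL}. So $w$ plays for nonlinear systems the role that the Cohen--Lenstra measure plays for random matrices.

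Third, Theorem \ref{thm:moments} is not a formal consequence of Theorem \ref{thm:law}. B\'ezout's bound is exponential in $n$, and the limit has a heavy tail, $\Pr(N_\infty\ge t)\ge\exp(-C\log^3t)$ for $t\geq 2$ (Remark \ref{rem:tail}). The main step is a bound for the moments of the intersection multiplicity that is uniform in the dimension and in the degrees (Theorem \ref{thm:mult}).

Fourth, the condition in (b) holds for all $d$ above a constant that does not depend on $n$. For small degrees and general coefficients we obtain the moments of $N^\circ$ only, and we do not know whether those of $N$ converge.

\subsection{Applications}

The same tools treat a fixed number of variables. For $n=1$ the next result recovers the theorem of Shmueli and part of that of Shen.

\begin{theorem}\label{thm:degree}
Fix $n$, and take balanced systems with all degrees equal to $d$. Let $N^\times$ be the number of isolated zeroes $(1:y)$ with $y\in(\Zp^\times)^n$. As $d\to\infty$, the law and all moments of $N^\times$ converge to limits that do not depend on the laws of the coefficients. The limiting mean is $(p-1)^n/(1+p+\dots+p^n)$.
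\end{theorem}

The limit law also governs other enumerative problems. Let $L_n$ be the number of $\Qp$-lines on a hypersurface of degree $2n-3$ in $\PP^n$ with independent uniform coefficients. Ait El Manssour and Lerario \cite{AEL} computed $\EE L_3$ and gave an asymptotic upper bound for $\EE L_n$.

\begin{theorem}\label{thm:lines}
The conclusion of Theorem \ref{thm:law} holds for the Fano scheme of lines on this hypersurface, with means $\lambda(R)/(1-q_R^{-2})$. Moreover
\[
\lim_{n\to\infty}\EE L_n=\frac{p^2}{p^2-1}.
\]
\end{theorem}

Several ideas below come from elsewhere. The change of variables in Section \ref{sec:mass} extends those of \cite{Se,Car}. The Fourier estimates in Section \ref{sec:law} follow Wood's method for random matrices \cite{Wo}. The inclusion--exclusion there is an instance of the M\"obius inversion of Sawin and Wood \cite{SW}, whose theory covers random rings, and we claim no novelty for the model of a power series ring with random relations. Bounding multiplicities by induction on the number of equations appears in Pukhlikov's work on the Gabrielov--Khovanskii problem \cite{Pu}. Proposition \ref{prop:excess} uses an argument of the kind introduced by Poonen \cite{Po}.

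\section{Preliminaries}

\subsection{Notation}\ \\

\begin{tabular}{rcl}
$c_n(q),\ c(q)$ &--& The products $\prod_{i=1}^n(1-q^{-i})$ and $\prod_{i\ge1}(1-q^{-i})$\\
${n\brack t}_q$ &--& The number of subspaces of codimension $t$ in $\mathbb F_q^n$; it is at most $4q^{t(n-t)}$\\
$W$ &--& The unramified extension of $\Zp$ with residue field $\mathbb F_q$, where $q=p^e$\\
$P,\ \mm$ &--& The ring $W[[y_1,\dots,y_n]]$ and its maximal ideal\\
$|A|,\ |Y|$ &--& The cardinality of a finite ring or group $A$; $|Y|=|A|$ if $Y=\Spec A$\\
$HL,\ L^j$ &--& The additive span of the products, for additive subgroups $H,L$ of a ring\\
$\vol$ &--& The Haar measure on $R^n$ of total mass $1$, for $R\in\CC$
\end{tabular}

\medskip
A \emph{finite subscheme} will always be a closed subscheme $\Spec A$ with $A$ of finite cardinality.

\subsection{Complete intersections}

Let $R\in\CC$ with $q_R=p^e$. There are $e$ ways to make $R$ a $W$-algebra. The kernel of any surjection $P\to R$ is minimally generated by $n$ elements \cite[Theorem 21.2]{Mat}. We use the following form of duality.

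\begin{theorem}[Tate {\cite[Appendix]{MR}}; Scheja--Storch \cite{SchS}]\label{thm:tate}
Let $A$ be a field or a complete discrete valuation ring, and let $B=A[[y_1,\dots,y_n]]/(g_1,\dots,g_n)$ be finite and free over $A$. Write $g_i(y)-g_i(z)=\sum_jg_{ij}(y,z)(y_j-z_j)$, and let $\Delta\in B\otimes_AB$ be the image of $\det(g_{ij})$. Then $\varphi\mapsto(\varphi\otimes1)\Delta$ is an isomorphism of $B$-modules $\Hom_A(B,A)\to B$. It sends the trace to the Jacobian determinant $J$ of $g$.
\end{theorem}

For $R=P/(g)\in\CC$, the ideal $\mathfrak J_R=JR$ is the Fitting ideal of $\Omega_{R/\Zp}$, so it depends only on $R$. By the theorem, the trace form of $R$ over $W$ is a perfect pairing twisted by $J$. Since $W$ is unramified, this gives
\begin{equation}\label{eq:disc}
|R/\mathfrak J_R|=|\disc R|_p^{-1}<\infty .
\end{equation}
Let $\ell\ge0$ be least with $p^\ell\in\mathfrak J_R$, and put $k(R)=2\ell+1$.

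\subsection{Hensel's lemma}

\begin{lemma}\label{lem:hensel}
Let $R\in\CC$, $g\in R[[y_1,\dots,y_n]]^n$ and $y\in\mm_R^n$, where $\mm_R^n$ denotes the set of $n$-tuples from the maximal ideal. Put $J=\det Dg(y)$. Suppose that $p^\ell\in JR$ and $g(y)\in p^{2\ell+1}R^n$. Then the ball $y+p^{\ell+1}R^n$ contains exactly one zero of $g$. The points $y'$ of this ball with $g(y')\in p^{2\ell+1}R^n$ have volume $|R/JR|\cdot\vol(p^{2\ell+1}R^n)$.
\end{lemma}

\begin{proof}
The matrix $p^\ell Dg(y)^{-1}$ is integral. By Taylor's formula,
\[
\Phi(u):=p^{-\ell-1}Dg(y)^{-1}g(y+p^{\ell+1}u)=b+u+pQ(u),
\]
with $b\in R^n$ and $Q\colon R^n\to R^n$ a $1$-Lipschitz map. So $\Phi$ is an isometry of $R^n$ onto itself. It has one zero and preserves volume. The points in question correspond to the $u$ with $\Phi(u)$ in the sublattice $p^\ell Dg(y)^{-1}R^n$, whose volume is $|R/JR|\vol(p^\ell R^n)$.
\end{proof}

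\subsection{Balanced variables}

\begin{lemma}\label{lem:balanced}
Let $\xi_1,\dots,\xi_s$ be independent and $\eps$-balanced.
\begin{enumerate}
\item If $V\subset\Fp^s$ is a subspace of codimension $h$, then $\Pr(\xi\bmod p\in V)\le(1-\eps)^h$.
\item Let $A$ be a finite $\Zp$-module. There is $\theta=\theta(\eps,|A|)<1$ such that for all $a_j\in A$ and every character $\chi$ of $A$,
\[
\Big|\EE\,\chi\Big(\sum_j\xi_ja_j\Big)\Big|\le\theta^{\#\{j\,:\,\chi(a_j)\ne1\}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $V$, some $h$ coordinates are determined by the others; this gives (1). If $\chi(a_j)\ne1$, then $\chi(\xi_ja_j)$ is a root of unity of order dividing $|A|$ that takes no value with probability above $1-\eps$; this gives (2).
\end{proof}

\section{Masses}\label{sec:mass}

We show that a ring in $\CC$ is determined by a finite quotient, and then compute how often it is presented by random relations.

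\begin{lemma}\label{lem:rigid}
Let $R\in\CC$ be a $W$-algebra with residue field $\mathbb F_q$, let $k=k(R)$, and let $g=(g_1,\dots,g_n)$ with $g_i\in P$. Let $S(g)$ be the set of $y\in\mm_R^n$ such that evaluation at $y$ induces an isomorphism $P/(g,p^k)\to R/p^k$. Then
\[
\vol S(g)=\#\Isom_W(P/(g),R)\cdot\frac{\vol(p^kR^n)}{|\disc R|_p}.
\]
Moreover, if $P/(g,p^k)\cong R/p^k$ as rings, then $P/(g)\cong R$.
\end{lemma}

\begin{proof}
Write $k=2\ell+1$, and let $y\in S(g)$ and $J=\det Dg(y)$. Computing the Fitting ideal of $\Omega_{(R/p^k)/W}$ in two ways gives $JR+p^kR=\mathfrak J_R$. Since $p^k\in p\mathfrak J_R$, Nakayama's lemma gives $JR=\mathfrak J_R$. So Lemma \ref{lem:hensel} applies, and the ball $y+p^{\ell+1}R^n$ contains a unique zero $y^*$ of $g$.

Evaluation at $y^*$ is a map $P/(g)\to R$ that is bijective modulo $p$. Hence it is onto, and $P/(g)$ is generated over $\Zp$ by $\operatorname{rank}R$ elements. So it is an isomorphism. Every $y'$ in the ball with $g(y')\in p^kR^n$ lies in $S(g)$, since it gives a surjection between finite rings of the same size. Conversely, every $W$-isomorphism $P/(g)\to R$ is evaluation at a zero $y^*\in S(g)$. Thus $S(g)$ is a disjoint union of sets indexed by these isomorphisms, with volumes given by Lemma \ref{lem:hensel} and \eqref{eq:disc}.

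Finally, a ring isomorphism $P/(g,p^k)\cong R/p^k$ is $W$-linear for one of the $W$-structures on $R$. For that structure $S(g)$ is not empty.
\end{proof}

\begin{proposition}\label{prop:local}
Let $g_1,\dots,g_n$ be independent and uniform in $P$. Almost surely $P/(g)$ is zero or belongs to $\CC$. If $R\in\CC$ has $q_R=q=p^e$, and $R/p$ has embedding dimension $r$, then
\[
\Pr(P/(g)\cong R)=e\,q^{-n}\,w(R)\,c_n(q)\prod_{i=n-r+1}^{n}(1-q^{-i}).
\]
\end{proposition}

\begin{proof}
Condition on $g_i\in\mm$ for all $i$. A prime ideal other than $\mm$ has measure zero, so almost surely $p,g_1,\dots,g_n$ is a system of parameters. Then $P$ is finite and free over $W[[T_1,\dots,T_n]]$ through $T_i\mapsto g_i$. Its discriminant is a nonzero power series, because $P$ is a domain of characteristic zero. Hence $P/(g-b)\in\CC$ for almost every $b\in(pW)^n$. As $g-b$ has the same law as $g$, the first claim follows.

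Fix a $W$-structure on $R$ and put $k=k(R)$. We compute $\EE\vol S(g)$ by Fubini's theorem. A point $y$ can lie in $S(g)$ only if evaluation $P\to R$ is onto, that is, only if the $y_i$ span $\mm_R$ modulo $p$ and the square of $\mm_R$. These points have volume $q^{-n}\prod_{i=n-r+1}^n(1-q^{-i})$.

For such a $y$, let $I$ be the kernel of $P\to R$ and $\bar I$ that of $P/p^k\to R/p^k$. Since $R$ is flat, $\bar I=I/p^kI$, and therefore
\begin{equation}\label{eq:conormal}
\dim_{\mathbb F_q}\bar I/\mm\bar I=n.
\end{equation}
The $g_i$ all lie in $\bar I$ with probability $|R/p^k|^{-n}=\vol(p^kR^n)$. Given this, they generate $\bar I$ with probability $c_n(q)$. Comparing with Lemma \ref{lem:rigid}, we get
\[
\EE\,\#\Isom_W(P/(g),R)=|\disc R|_p\,q^{-n}c_n(q)\prod_{i=n-r+1}^n(1-q^{-i}).
\]
Summing over the $e$ structures gives $\#\Aut R\cdot\Pr(P/(g)\cong R)$ on the left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
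The ring $P/(g)$ is nonzero with probability $q^{-n}$, so
\[
\sum_{q_R=q}w(R)\prod_{i=n-r(R)+1}^n(1-q^{-i})=\frac1{e\,c_n(q)},
\]
where $r(R)$ is the embedding dimension of $R/p$. The product is zero for $n<r(R)$, and then increases to $1$. We conclude by monotone convergence.
\end{proof}

\begin{remark}\label{rem:tail}
For $n=e=1$, the event that $g$ is a unit times an Eisenstein polynomial of given degree yields Serre's formula.

Now take $e=1$, any $n$, and the event that $g_i\equiv y_i^2-py_i\bmod\mm^3$ for all $i$. It has probability $p^{-n\binom{n+3}2}$. On it, $p^{-2}g_i(pu)\equiv u_i^2-u_i\bmod p$, so $g$ has at least $2^n$ zeroes. By Proposition \ref{prop:local}, the rings with at least $2^n$ points over $\Zp$ have total weight at least $p^{-n\binom{n+3}2}$. This gives the lower bound for the tail of $N_\infty$ stated in the introduction.
\end{remark}

\section{The limit law}\label{sec:law}

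\subsection{A criterion}

The law of a zero scheme is controlled by the probabilities that it contains small finite subschemes.

\begin{proposition}\label{prop:criterion}
Let $\mathcal X_n$ be smooth projective $\Zp$-schemes of relative dimension $D=D_n\to\infty$. Suppose that for each $e$ there are $(\kappa_e+o(1))p^{eD}/e$ closed points of degree $e$. Let $Z\subset\mathcal X_n$ be a random closed subscheme, locally cut out by $D$ equations. Suppose that for every $M$,
\begin{equation}\label{eq:U}
\sum_{|Y|\le M}\big|\Pr(Y\subset Z)-|Y|^{-D}\big|\longrightarrow0,
\end{equation}
where $Y$ runs over the finite subschemes of $\mathcal X_n$. Then $\sum_{|Y|\le M}\Pr(Y\subset Z)$ is bounded in $n$. The conclusion of Theorem \ref{thm:law} holds for $Z$, with means $\kappa_ec(q)w(R)$ for $q_R=q=p^e$.
\end{proposition}

\begin{proof}
The completed local ring $\mathcal O_x$ of $\mathcal X_n$ at a point of degree $e$ is isomorphic to $W[[y_1,\dots,y_D]]$. It has at most $eq^{-D}|A|^D$ surjections onto a given finite local ring $A$. Summing over $x$ and taking products over connected components shows that
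\begin{equation}\label{eq:bounded}
\sum_{|Y|\le M}|Y|^{-D}=O_M(1).
\end{equation}
With \eqref{eq:U}, this gives the first claim.

We compare $Z$ with $Z^*=\coprod_x\Spec\mathcal O_x/(g_x)$, where the $g_x$ are independent uniform $D$-tuples in $\mathcal O_x$. For this model $\Pr(Y\subset Z^*)=|Y|^{-D}$ exactly, and different points are independent. By Proposition \ref{prop:local}, the joint factorial moments of its counts $X_R^*$ converge to those of independent Poisson variables with the stated means. We show that the factorial moments for $Z$ and $Z^*$ differ by $o(1)$.

Let $R\in\CC$ and $k=k(R)$, and let $Y\cong\Spec R/p^k$ be a finite subscheme supported at $x$. Let $\bar I\subset\mathcal O_x/p^k$ be its ideal and put $U=\bar I/\mm\bar I$. The surjection $\mathcal O_x\to R/p^k$ lifts to $R$, so $\dim U=D$ by \eqref{eq:conormal}. If $Y\subset Z$, let $r$ be the codimension in $U$ of the span of the local equations of $Z$. Let $\chi(Y)$ be the indicator of the event that $Y\subset Z$ and $r=0$. By Nakayama's lemma and Lemma \ref{lem:rigid}, $R_x\cong R$ if and only if $\chi(Y)=1$ for some such $Y$ at $x$, and this $Y$ is unique.

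The preimage in $\bar I$ of a subspace $U'\subset U$ of codimension $t$ defines a finite subscheme $Y_{U'}$ with $|Y_{U'}|=q^t|Y|$. Put
\[
S_t(Y)=q^{\binom t2}\,\#\{U'\text{ of codimension }t:\ Y_{U'}\subset Z\}.
\]
This is $q^{\binom t2}{r\brack t}_q$ if $Y\subset Z$, and $0$ otherwise. For $r\ge1$, induction on $T$ gives
\[
\sum_{t=0}^T(-1)^tq^{\binom t2}{r\brack t}_q=(-1)^Tq^{\binom{T+1}2}{r-1\brack T}_q ,
\]
and ${r-1\brack T}_q\le{r\brack T+1}_q$. Hence $B_T(Y)=\sum_{t\le T}(-1)^tS_t(Y)$ satisfies $|\chi-B_T|\le S_{T+1}$.

Now fix $R_1,\dots,R_m\in\CC$, with repetitions allowed. The corresponding factorial moment is $\EE\sum\prod_l\chi(Y_l)$, where the sum is over tuples of subschemes $Y_l\cong\Spec R_l/p^{k(R_l)}$ with distinct supports. Since $\chi\le S_0$,
\begin{equation}\label{eq:bonf}
\Big|\sum\prod_l\chi(Y_l)-\sum\prod_lB_T(Y_l)\Big|\le\sum\Big(\prod_l\big(S_0+S_{T+1}\big)(Y_l)-\prod_lS_0(Y_l)\Big).
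\end{equation}
The second sum on the left and the sum on the right are linear combinations of the indicators of events $Y\subset Z$. The sizes $|Y|$ and the coefficients are bounded independently of $n$, because a ring of bounded size has boundedly many quotients. By \eqref{eq:U}, the expectations of these two sums for $Z$ and for $Z^*$ differ by $o(1)$. For $Z^*$,
\[
\EE S_t(Y)=q^{\binom t2}{D\brack t}_q\,(q^t|Y|)^{-D}\le4q^{-t(t+1)/2}|Y|^{-D}.
\]
By independence and \eqref{eq:bounded}, the right side of \eqref{eq:bonf} for $Z^*$ has expectation $O(2^{-T})$, uniformly in $n$. Letting $n\to\infty$ and then $T\to\infty$ proves the claim on factorial moments. So any finitely many of the $X_R$ converge jointly to the Poisson limit.

By \eqref{eq:U}, the expected number of points of $Z$ of degree $e$ tends to $\kappa_e/e$. By Theorem \ref{thm:mass}, this is the sum of the limiting means over all $R$ with $q_R=p^e$. So the expected number of points of degree $e$ whose ring lies outside a large finite subset of $\CC$ is eventually as small as we like. Both assertions of Theorem \ref{thm:law} follow.
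\end{proof}

\subsection{Balanced systems}

Fix a nonzero finite $\Zp$-algebra $A$. Let $E_n$ be the set of $x\in A^{n+1}$ that define a closed immersion $\Spec A\to\PP^n$. For a balanced system, let $u(x)$ and $v(x)$ be the largest and the smallest of the numbers
\[
|A|^{-1},\quad\Pr(f_1(x)=0),\ \dots,\ \Pr(f_n(x)=0).
\]

\begin{proposition}\label{prop:U}
We have $\sum_{x\in E_n}\big(u(x)^n-v(x)^n\big)\to0$. In particular $\sum_{x\in E_n}u(x)^n$ is bounded.
\end{proposition}

\begin{proof}
Let $L\subset A$ be the additive span of the entries of $x$. We first claim that for every subgroup $H\subset L$ and every $d\ge2$,
\begin{equation}\label{eq:growth}
|HL^{d-1}|\ge|H|,\qquad\text{and}\qquad|L^d|>|H|\ \text{ if }H\ne A.
\end{equation}
Tensoring with $W$ raises all cardinalities to the same power. The ring $A\otimes W$ has at most $\log_2|A|$ maximal ideals, and none of them contains $L\otimes W$. A finite $W$-module is not a union of $q$ proper submodules. So for large $q$ we may assume, after tensoring, that $L$ contains a unit, and after scaling that $1\in L$. The first inequality is then clear. Since $x$ is a closed immersion, $L$ generates $A$ as an algebra. So either $L=A$, or $L\subsetneq L^2\subset L^d$. This proves the second inequality.

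Let $\delta>0$ be small. Let $H=H(x)$ be generated by the values that occur at least $\delta n$ times among the entries of $x$. Fix $i$, and put $d=d_i$ and $G=HL^{d-1}$. Suppose that a character $\chi$ of $A$ is nontrivial on $G$. Then $\chi(ax^\beta)\ne1$ for some frequent value $a$ and some $\beta$ with $|\beta|=d-1$. So $\chi$ is nontrivial on at least $\delta n$ of the monomials $x^\alpha$. Fourier inversion and Lemma \ref{lem:balanced}(2) give
\[
\Big|\Pr(f_i(x)=0)-\frac{\Pr(f_i(x)\in G)}{|G|}\Big|\le\theta^{\delta n}.
\]

If $H=A$, then $G=A$, so $u(x)$ and $v(x)$ are within $\theta^{\delta n}$ of $|A|^{-1}$. There are at most $|A|^{n+1}$ such $x$, and they contribute $O(n\theta^{\delta n})$ to the sum.

Suppose that $H\ne A$. If $|G|>|H|$, then $1/|G|\le1/(p|H|)\le(1-\eps)/|H|$. Otherwise \eqref{eq:growth} gives $|G|=|H|$ and $L^d\not\subset G$. Then some monomial $x^\alpha$ lies outside $G$, and conditioning on the other coefficients gives $\Pr(f_i(x)\in G)\le1-\eps$. In both cases
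\[
u(x)\le\frac{1-\eps}{|H|}+\theta^{\delta n}.
\]
At most $|A|\delta n$ entries of $x$ lie outside $H$. So for large $n$ there are at most $|H|^{n+1}\exp(\eta n)$ tuples with a given $H$, where $\eta\to0$ as $\delta\to0$. Choosing $\delta$ with $(1-\eps)\exp(\eta)<1$, we find that $\sum u(x)^n$ over these tuples tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
There are finitely many rings $A$ with $|A|\le M$. Every finite subscheme $Y\cong\Spec A$ of $\PP^n$ comes from some $x\in E_n$, and both $\Pr(Y\subset Z)$ and $|Y|^{-n}$ lie between $v(x)^n$ and $u(x)^n$. So \eqref{eq:U} holds. Apply Proposition \ref{prop:criterion} with $\kappa_e=(1-p^{-e})^{-1}$.
\end{proof}

\section{Moments}\label{sec:moments}

\subsection{A bound for lengths}

A linear system of small codimension can only cut out an isolated point of small length. What matters is that the bound below is subexponential in $h$ and independent of $n$ and $d$. Put $B(h)=h^{2\lceil\sqrt{2h}\,\rceil}$.

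\begin{lemma}\label{lem:length}
Let $K$ be an algebraically closed field and $d\ge2$. Let $V$ be a subspace of codimension at most $h$ in the space $K[y_1,\dots,y_n]_{\le d}$ of polynomials of degree at most $d$. Suppose that the origin is an isolated common zero of $V$. Then $Q=K[[y]]/(V)$ has dimension at most $B(h)$.
\end{lemma}

\begin{proof}
Let $H(j)$ be the dimension of the image of $K[y]_{\le j}$ in $Q$. Then $H(0)=1$, $H(d)\le h$, and $H$ increases strictly until it reaches $\dim Q$. So if $d\ge h$, we have $\dim Q\le h$.

Suppose that $d<h$. The linear forms that vanish in $Q$ make up a space of dimension $n-s$, with $s=H(1)-1<h$. Take a basis of this space together with $s$ general elements of $V$. These $n$ polynomials $g$ have an isolated zero at the origin, and $Q$ is a quotient of $Q'=K[[y]]/(g)$. The element $\Delta$ of Theorem \ref{thm:tate} is represented by a polynomial of degree at most $s(d-1)<h^2$. By that theorem, $Q'$ is spanned by polynomials of degree less than $h^2$. Hence $\dim Q=H(h^2-1)$.

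Now $H$ is the Hilbert function of a standard graded algebra, and $H(2)\le h\le\binom{r+2}2$ for $r=\lceil\sqrt{2h}\,\rceil$. Macaulay's growth theorem \cite[Theorem 4.2.10]{BH} then gives $H(j)\le\binom{r+j}j\le(j+1)^r$ for all $j\ge2$.
\end{proof}

\subsection{Multiplicities modulo $p$}

For $x\in\PP^n(\Fp)$, let $\mu_x$ be the length of $\bar Z$ at $x$ if $x$ is an isolated point of $\bar Z$, and $0$ otherwise. Let $u(x)$ be as in Proposition \ref{prop:U}, with $A=\Fp$.

\begin{theorem}\label{thm:mult}
For every balanced system and every $m\ge1$, we have $\EE\mu_x^m\le C\,u(x)^n$. The constant $C$ depends only on $p$, $\eps$ and $m$.
\end{theorem}

\begin{proof}
Order the equations so that $d_1\le\dots\le d_n$ and reduce them modulo $p$. Dehomogenize them in a standard chart containing $x$, and take $x$ as the origin. There are finitely many possible systems. So we can choose linear forms $y_n,y_{n-1},\dots,y_1$ over $K=\overline{\mathbb F}_p$ in turn, each outside finitely many proper subspaces, such that the following hold for all possible systems and all $i$.
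\begin{enumerate}
\item[(i)] If $f_1,\dots,f_i$ cut out a germ of codimension $i$ at the origin, then the origin is an isolated zero of $f_1,\dots,f_i,y_{i+1},\dots,y_n$.
\item[(ii)] If $f_1,\dots,f_{i-1}$ cut out a germ of codimension $i-1$, then $f_1,\dots,f_{i-1},y_{i+1},\dots,y_n$ cut out a curve germ $\Gamma$, and $y_i$ does not vanish on the tangent line of any branch of $\Gamma$.
\item[(iii)] The subspace $y_{i+1}=\dots=y_n=0$ meets every $\Fp$-rational subspace of dimension at most $n-i$ only at the origin.
\end{enumerate}
In the situation of (i), put
\[
e_i=\dim K[[y]]/(f_1,\dots,f_i,y_{i+1},\dots,y_n),
\]
and otherwise put $e_i=0$. Then $e_0=1$ and $e_n=\mu_x$, and $e_i>0$ implies $e_{i-1}>0$.

Fix $f_1,\dots,f_{i-1}$ with $e_{i-1}>0$, and put $j=n-i+1$. For a branch $\gamma$ of $\Gamma$, let $m_\gamma$ be its multiplicity as a component of $\Gamma$. Let $\omega_\gamma=\ord_\gamma y_i$. By (ii), this is the least order on $\gamma$ of a function vanishing at the origin. Since $\Gamma$ is Cohen--Macaulay,
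\[
e_{i-1}=\sum_\gamma m_\gamma\omega_\gamma,\qquad e_i=\sum_\gamma m_\gamma\ord_\gamma f_i\quad\text{if }e_i>0.
\]
So when $e_i>0$, the ratio $e_i/e_{i-1}$ is an average of the ratios $\ord_\gamma f_i/\omega_\gamma\ge1$, with weights that do not depend on $f_i$.

Fix $\gamma$, and let $V_a\subset K[y]_{\le d_i}$ consist of the polynomials of order at least $a$ on $\gamma$. Let $V_a'$ be the subspace of those defined over $\Fp$, and let $h(a)$ be its codimension among all polynomials over $\Fp$ of degree at most $d_i$. Suppose that $e_i>0$ and $a=\ord_\gamma f_i>\omega_\gamma$. We claim that
\[
h(a)>j\qquad\text{and}\qquad a/\omega_\gamma\le B(h(a)).
\]
Every element of $V_a'$ vanishes at the origin, and its linear part vanishes on the tangent line of $\gamma$. By (iii), the smallest $\Fp$-rational subspace containing that line has dimension at least $j$. This gives the first inequality. For the second, $V_a$ contains $f_1,\dots,f_i,y_{i+1},\dots,y_n$, so the origin is an isolated zero of $V_a$. Its codimension is at most $h(a)$. By Lemma \ref{lem:length}, $y_i^{B(h(a))}$ lies in the ideal of $K[[y]]$ generated by $V_a$, so it has order at least $a$ on $\gamma$.

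The spaces $V_a'$ are nested and do not depend on $f_i$, so at most one of them has any given codimension. Lemma \ref{lem:balanced}(1) therefore gives
\[
\EE\big[(\ord_\gamma f_i/\omega_\gamma)^m\,\mathbf 1_{e_i>0}\big]\le u(x)+\eta_j,\qquad\eta_j:=\sum_{h>j}(1-\eps)^hB(h)^m .
\]
By convexity, $\EE[e_i^m\mid f_1,\dots,f_{i-1}]\le(u(x)+\eta_j)\,e_{i-1}^m$. Since $u(x)\ge1/p$, we conclude that
\[
\EE\mu_x^m\le u(x)^n\prod_{j\ge1}(1+p\eta_j).
\]
The product converges because $\log B(h)=o(h)$.
\end{proof}

\subsection{Uniform coefficients}

For uniform coefficients we can also control the zeroes above non-isolated points of $\bar Z$. We replace Lemma \ref{lem:length} by Jensen's inequality on a sequence of shrinking polydiscs. Let $N_x$ be the number of zeroes in $\PP^n(\Qp)$ that reduce to $x$.

\begin{proposition}\label{prop:haar}
For uniform coefficients, $\EE N_x^m\le Cp^{-n}$ for all $x\in\PP^n(\Fp)$. The constant $C$ depends only on $p$ and $m$.
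\end{proposition}

\begin{proof}
By invariance we may take $x=(1:0:\dots:0)$ and dehomogenize, with coordinates $y$. Condition on $f_i(0)\in p\Zp$ for all $i$. This has probability $p^{-n}$, and otherwise $N_x=0$. Almost surely each $f_1,\dots,f_i$ is a regular sequence over $\Qp$.

In a complete algebraically closed extension $\Omega$ of $\mathbb C_p$, choose an integral $n\times n$ matrix $T$ and integers $t_1,\dots,t_n$ such that the residues of all these $n^2+n$ elements are algebraically independent over $\Fp$. Put $z=Ty$. For $\rho\in\mathbb C_p$ with $p^{-1}\le|\rho|<1$, consider the affinoid space
\[
Y_i(\rho)=\{f_1=\dots=f_i=0,\ \|y\|\le|\rho|\}.
\]
Its image in the reduction of the polydisc lies in a variety of dimension at most $n-i$ defined over $\overline{\mathbb F}_p$. The generic projection $(z_{i+1},\dots,z_n)$ is finite on that variety. A map of affinoids is finite if its reduction is \cite[\S6.3.5]{BGR}, so this projection is finite from $Y_i(\rho)$ to the polydisc of radius $|\rho|$ and dimension $n-i$. It is flat, because $Y_i(\rho)$ is Cohen--Macaulay. Let $e_i(\rho)$ be its degree. Then $e_0(\rho)=1$ and $e_n(\rho)\ge N_x$.

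Fix $f_1,\dots,f_{i-1}$, put $j=n-i+1$, and let $p^{-1}\le|\rho'|=p^{-\delta}|\rho|$ with $\delta>0$. Setting $z_l=\rho't_l$ for $l>i$ in $Y_{i-1}(\rho)$ gives a curve. It is finite and flat of degree $e=e_{i-1}(\rho)$ over the disc $|z_i|\le|\rho|$. Let $\Phi(z_i)$ be the norm of $f_i$ from this curve. As $|f_i|\le|\rho|$ on the polydisc, we have $|\Phi|\le|\rho|^e$. Also $\Phi$ has at least $e_i(\rho')$ zeroes with $|z_i|\le|\rho'|$, counted with multiplicity. Weierstrass preparation gives $|\Phi(\rho't_i)|\le p^{-\delta e_i(\rho')}|\rho|^e$, that is,
\begin{equation}\label{eq:jensen}
e_i(\rho')\le\sum_\zeta\frac1\delta\log_p\frac{|\rho|}{|f_i(\zeta)|}.
\end{equation}
Here $\zeta$ runs with multiplicity over the $e$ points of the curve with $z_i=\rho't_i$. These points do not depend on $f_i$.

Fix $\zeta$, and choose an orthogonal $\Zp$-basis of $\Lambda=\sum_l\Zp\,y_l(\zeta)\subset\Omega$. At least $j$ basis vectors have absolute value at least $|\rho'|$. Otherwise some linear combination of the $j$ numbers $z_l(\zeta)=\rho't_l$, $l\ge i$, with coefficients in $\mathbb C_p(T)$ of maximal absolute value $1$, would have absolute value below $|\rho'|$. This would contradict the independence of the residues. The linear part of $f_i$ at $\zeta$ is uniform in $\Lambda$ and independent of the other terms. Hence
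\[
\Pr\big(|f_i(\zeta)|<p^{-a}|\rho'|\big)\le p^{-j(a+1)}\qquad(a=0,1,\dots).
\]
Take $\delta=1/(4j^2)$. Each term of \eqref{eq:jensen} is nonnegative, and is at most $1$ unless $|f_i(\zeta)|<|\rho'|$. Its $m$-th moment is therefore at most
\[
1+\sum_{a\ge0}p^{-j(a+1)}\big(1+4j^2(a+1)\big)^m\le1+C'j^{2m}p^{-j}.
\]
By convexity, $\EE[e_i(\rho')^m\mid f_1,\dots,f_{i-1}]\le(1+C'j^{2m}p^{-j})\,e_{i-1}(\rho)^m$. We start at radius $p^{-1/2}$ and apply this for $i=1,\dots,n$. Since $\sum1/(4j^2)<1/2$, the radius stays above $p^{-1}$. The product of the factors is bounded.
\end{proof}

\subsection{Components of positive dimension}

\begin{proposition}\label{prop:excess}
Take a balanced system with all degrees equal to $d$, and suppose that $\beta=p(1-\eps)^{(d+1)/2}\le1$. Then $\Pr(\dim\bar Z>0)\le4n(2d)^n\beta^{n+1}$.
\end{proposition}

\begin{proof}
Let $X$ be an $\Fp$-irreducible variety of positive dimension whose span has dimension $s$. We claim that $X$ imposes at least $(s+1)(d+1)/2$ conditions on forms of degree $d$.

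Add the geometric components of $X$ one at a time. Suppose that a component $X'$, with span of dimension $s'\ge1$, increases the rank of the span by $t>0$. Then $t\le s'+1\le2s'$. The linear forms vanishing on the earlier components restrict to a space of dimension $t$ on $X'$. In a domain over an algebraically closed field, nonzero finite-dimensional subspaces satisfy $\dim UV\ge\dim U+\dim V-1$. So the multiples of degree $d$ of these linear forms restrict to a space of dimension at least $t+(d-1)s'\ge t(d+1)/2$. Summing over the components proves the claim. By Lemma \ref{lem:balanced}(1), each $f_i$ vanishes on $X$ with probability at most $(1-\eps)^{(s+1)(d+1)/2}$.

Suppose that $\bar Z$ contains such a variety $X$, with span $\Lambda$. Put $X_0=\Lambda$. Let $X_i=X_{i-1}$ if $f_i$ vanishes on $X_{i-1}$. Otherwise call $i$ a \emph{cut}, and let $X_i$ be an $\Fp$-irreducible component of $X_{i-1}\cap\{f_i=0\}$ containing $X$. Every $X_i$ has positive dimension and spans $\Lambda$, and there are at most $s-1$ cuts.

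Fix $\Lambda$ and the set of cuts, and consider the sum of the degrees of all varieties of positive dimension spanning $\Lambda$ that can be reached in this way at step $i$. At a cut, B\'ezout's theorem shows that the sum is multiplied by at most $d$. At each of the other steps, which number at least $n-s+1$, its expectation is multiplied by at most $(1-\eps)^{(s+1)(d+1)/2}$. There are at most $4p^{(s+1)(n-s)}$ choices of $\Lambda$ and $2^n$ sets of cuts. So the probability is at most $4(2d)^n\sum_{s=1}^n\beta^{(s+1)(n-s+1)}$, and every exponent is at least $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Let $F=\#Z(\Fp)$. Its factorial moments are multiples of sums of $\Pr(Y\subset Z)$ over subschemes of bounded size, so they are bounded by Proposition \ref{prop:criterion}. If random variables $\nu_x\ge0$ vanish for $x\notin Z(\Fp)$, then $\sum_x\nu_x\le F\max_x\nu_x$. Hence
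\[
\EE\Big(\sum_x\nu_x\Big)^m\le\big(\EE F^{2m}\big)^{1/2}\Big(\sum_x\EE\nu_x^{2m}\Big)^{1/2}.
\]
If $x$ is isolated in $\bar Z$, then $R_x$ is free of rank $\mu_x$ over $\Zp$, so $N^\circ\le\sum_x\mu_x$. Take $\nu_x=\mu_x$. By Theorem \ref{thm:mult} and Proposition \ref{prop:U}, all moments of $N^\circ$ are bounded. Together with convergence in law, this shows that the moments of $N_\infty$ are finite and are the limits of those of $N^\circ$.

Case (a) follows in the same way, with $\nu_x=N_x$ and Proposition \ref{prop:haar}. In that case $\EE N=1$ for equal degrees by \cite[\S5.1]{KL}, so $\EE N_\infty=1$.

In case (b), we have $N=N^\circ$ unless $\dim\bar Z>0$, and always $N\le d^n$. By Proposition \ref{prop:excess},
\[
0\le\EE N^m-\EE(N^\circ)^m\le4n(2d^{m+1}\beta)^n\le4n2^{-n}.\qedhere
\]
\end{proof}

\section{How many zeroes in large degree, and how many lines?}

\subsection{Systems of large degree}

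\begin{proof}[Proof of Theorem \ref{thm:degree}]
Dehomogenize by setting $x_0=1$. Let $\mathcal O$ be the product of the completed local rings of $\mathbb A^n_{\Zp}$ at the points of $(\Fp^\times)^n$. Let $A$ be a finite quotient of $\mathcal O$, and $\chi$ a nontrivial character of $A$. The monomials $y^\alpha$ span $A$ additively. They are periodic in $\alpha$, because the $y_l$ are units. So the number of $\alpha$ with $|\alpha|\le d$ and $\chi(y^\alpha)\ne1$ tends to infinity with $d$. By Lemma \ref{lem:balanced}(2), the system converges in law to a uniform element of $\mathcal O^n$.

By Lemma \ref{lem:rigid} and Nakayama's lemma, the sets $\{g:P/(g)\cong R\}$ for $R\in\CC\cup\{0\}$ are open. They are disjoint, and by Proposition \ref{prop:local} they have total measure one. Hence the rings at the points of $(\Fp^\times)^n$ converge in law to independent copies of $P/(g)$. So $N^\times$ converges in law to a universal limit.

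If $\dim\bar Z\le0$, then $N^\times\le\sum_x\mu_x$, which has bounded moments by Theorem \ref{thm:mult}. Otherwise $N^\times\le d^n$, and by Proposition \ref{prop:excess} this case has probability exponentially small in $d$. So all moments converge.

To identify the mean, take uniform coefficients. The total mean is then $1$ by \cite{KL}, and by invariance it is shared equally among the points of $\PP^n(\Fp)$.
\end{proof}

\subsection{Lines on hypersurfaces}

Let $\mathbb G$ be the Grassmannian of lines in $\PP^n$. It has relative dimension $D=2n-2$, and $\kappa_e=(1-p^{-e})^{-1}(1-p^{-2e})^{-1}$. The Fano scheme $Z\subset\mathbb G$ of a form $f$ of degree $D-1$ is locally cut out by $D$ equations.

Let $A$ be a finite $\Zp$-algebra. A closed immersion $\Spec A\to\mathbb G$ is given by linear forms $x_0,\dots,x_n\in A[s,t]$ that generate $As+At$ as an $A$-module. Let $L$ be their additive span. Whether the forms define a closed immersion depends only on $L$.

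\begin{lemma}\label{lem:lines}
If the forms define a closed immersion and $L\ne As+At$, then there are $b,\sigma>0$ such that $\sigma^2>|L|$ and $|L^j|\ge\sigma^{j-b}$ for all $j\geq1$.
\end{lemma}

\begin{proof}
As in the proof of \eqref{eq:growth}, after tensoring with a large $W$ we may assume that $L$ contains an $A$-basis of $As+At$. We may take this basis to be $s,t$. Let $A_1$ and $A_2$ be the groups of coefficients of $s$ and of $t$ in elements of $L$. They contain the coordinates of our point in an affine chart of $\mathbb G$, so they generate $A$ as an algebra.

The group $L^j$ contains $s^it^{j-1-i}L$ for $0\le i<j$. Filtering by the degree in $s$ gives $|L^j|\ge|A_1|^j$, and likewise $|L^j|\ge|A_2|^j$. If $L\ne A_1s+A_2t$, then $|L|<|A_1||A_2|$, and we take $\sigma=\max(|A_1|,|A_2|)$.

Suppose that $L=A_1s+A_2t$. For some $b'$, the ring $A$ is spanned by products of at most $b'$ elements of $A_1\cup A_2$. Then $L^j$ contains $As^it^{j-i}$ for $b'\le i\le j-b'$, and we take $\sigma=|A|$.
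\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
The binary form $f(x_0,\dots,x_n)$ is uniform in $L^{2n-3}$. So the subscheme $Y$ defined by $x$ lies in $Z$ with probability $|L^{2n-3}|^{-1}$. If $L=As+At$, this is exactly $|Y|^{-D}$. Each of the finitely many other groups $L$ comes from at most $|L|^{n+1}$ tuples. It contributes at most
\[
|L|^{n+1}\big(|L^{2n-3}|^{-1}+|A|^{-(2n-2)}\big)
\]
to the sum in \eqref{eq:U}, and this tends to zero by Lemma \ref{lem:lines}. Proposition \ref{prop:criterion} now gives the limit law. The limit of $L_n$ in law has mean $\EE N_\infty/(1-p^{-2})=p^2/(p^2-1)$.

It remains to show that $L_n$ is uniformly integrable. Almost surely all the lines are nondegenerate zeroes \cite{AEL}. Let $L_{n,j}$ count those where the Jacobian determinant has valuation $j$, and put $F_j=\#Z(\mathbb Z/p^{2j+1})$. Lemma \ref{lem:hensel} with $R=\Zp$ gives $p^jL_{n,j}\le F_j$.

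The restriction of $f$ to a line over $\mathbb Z/p^{2j+1}$ is uniform, so $\EE F_j=\#\mathbb G(\Fp)\,p^{-D}$, which is bounded in $n$ and $j$. For fixed $j$, the second moment $\EE F_j^2$ is bounded by Proposition \ref{prop:criterion}. Indeed, the union of two points counted by $F_j$ is a finite subscheme of bounded size, and it arises from boundedly many pairs. So for every $j_0$, the variable $L_n$ is the sum of one that is bounded in mean square and a nonnegative one of mean $O(p^{-j_0})$. This proves uniform integrability.
\end{proof}

\begin{thebibliography}{AADL}

\bibitem[AEL]{AEL} R. Ait El Manssour and A. Lerario, \emph{Probabilistic enumerative geometry over $p$-adic numbers: linear spaces on complete intersections}, arXiv:2011.07558.

\bibitem[AADL]{AADL} D. Armentano, J.-M. Aza\"is, F. Dalmao and J. Le\'on, \emph{Central limit theorem for the number of real roots of Kostlan Shub Smale random polynomial systems}, Amer. J. Math. 143 (2021).

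\bibitem[BCFG]{BCFG} M. Bhargava, J. Cremona, T. Fisher and S. Gajovi\'c, \emph{The density of polynomials of degree $n$ over $\Zp$ having exactly $r$ roots in $\Qp$}, arXiv:2101.09590.

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.

\bibitem[BH]{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay Rings}, Cambridge University Press, 1998.

\bibitem[BKL]{BKL} P. B\"urgisser, A. Kulkarni and A. Lerario, \emph{Nonarchimedean integral geometry}, arXiv:2206.03708.

\bibitem[Car]{Car} X. Caruso, \emph{Where are the zeroes of a random $p$-adic polynomial?}, arXiv:2110.03942.

\bibitem[CL]{CL} H. Cohen and H. W. Lenstra, \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984.

\bibitem[EK]{EK} A. Edelman and E. Kostlan, \emph{How many zeros of a random polynomial are real?}, Bull. Amer. Math. Soc. 32 (1995).

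\bibitem[Ev]{Ev} S. N. Evans, \emph{The expected number of zeros of a random system of $p$-adic polynomials}, arXiv:math/0602478.

\bibitem[FB]{FB} G. Fusco and E. Bach, \emph{Phase transition of multivariate polynomial systems}, Technical Report 1588, University of Wisconsin--Madison, 2006.

\bibitem[KL]{KL} A. Kulkarni and A. Lerario, \emph{$p$-adic integral geometry}, arXiv:1908.04775.

\bibitem[Mat]{Mat} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge University Press, 1986.

\bibitem[MR]{MR} B. Mazur and L. Roberts, \emph{Local Euler characteristics}, Invent. Math. 9 (1970).

\bibitem[Po]{Po} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

\bibitem[Pu]{Pu} A. Pukhlikov, \emph{On the multiplicity of solutions of a system of algebraic equations}, arXiv:1205.1995.

\bibitem[SW]{SW} W. Sawin and M. M. Wood, \emph{The moment problem for random objects in a category}, arXiv:2210.06279.

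\bibitem[SchS]{SchS} G. Scheja and U. Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. 278/279 (1975).

\bibitem[Se]{Se} J.-P. Serre, \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris 286 (1978).

\bibitem[Shen]{Shen} J. Shen, \emph{The resultant distribution method: universality for $p$-adic random matrices and polynomials}, arXiv:2608.06576.

\bibitem[Shm]{Shm} R. Shmueli, \emph{The expected number of roots over the field of $p$-adic numbers}, arXiv:2101.03561.

\bibitem[ShSm]{ShSm} M. Shub and S. Smale, \emph{Complexity of Bezout's theorem II: volumes and probabilities}, in Computational Algebraic Geometry, Birkh\"auser, 1993.

\bibitem[Wo]{Wo} M. M. Wood, \emph{Random integral matrices and the Cohen--Lenstra heuristics}, Amer. J. Math. 141 (2019).

\end{thebibliography}

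\end{document}
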